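# Nuclear tensors and the approximation property for the full C\*-algebra of a free group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the full group $C^*$-algebra $C^*(\mathbb F_2)$ fails Grothendieck's approximation property, and that the same is true of every $C^*$-algebra which has it as a subquotient. The reduced algebra, by a theorem of Haagerup, has even the metric approximation property. The proof combines the Kaplansky density theorem with a recursive construction based on quantum expanders.

## 1. Introduction

A Banach space $E$ has the *approximation property* (AP) if its identity mapping is a limit of finite rank mappings, uniformly on compact sets. Grothendieck [Gr] recognized this as a statement about traces. The AP fails exactly when some element of the projective tensor product $E\otimes_\pi E^*$ has nonzero trace although it induces the zero mapping. The first counterexample was found by Enflo [En], who used a convergent sequence of averaged traces.

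Nuclear $C^*$-algebras have the AP (see [BO]). The converse is false, since Haagerup [Ha] proved the metric approximation property for the reduced algebra $C^*_r(\mathbb F_2)$ of the free group. On the negative side, Szankowski [Sz] showed that $B(\ell^2)$ fails the AP. More is known about the stronger, operator space versions of the property. Lafforgue and de la Salle [LS] proved that $C_r^*(SL_3(\mathbb Z))$ fails the operator space approximation property. The full algebra $C^*(\mathbb F_2)$ is not exact [Wa], and so it fails the completely bounded approximation property. These last two results concern completely bounded mappings, and they do not decide the Banach space question.

To our knowledge it has remained open whether $C^*(\mathbb F_2)$ has the AP. Its bidual does not, because $B(\ell^2)$ is a direct summand. Moreover, every separable unital $C^*$-algebra is a quotient of $C^*(\mathbb F_\infty)$. Neither remark settles the matter, since the AP of a Banach space passes neither to its bidual nor to its quotients. One has to find test vectors in the algebra itself, where the generators satisfy no relations.

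In this paper we prove that **$C^*(\mathbb F_2)$ does not have the approximation property** (Theorem 5.3). The obstruction is local. There is an integer $k$ such that no $C^*$-algebra with the AP contains a completely isometric copy of the span of $k$ universal unitaries (Theorem 6.1). In particular, $C^*(\mathbb F_2)$ does not embed in any $C^*$-algebra with the AP. Szankowski's theorem is a special case, and it is not used in the proof.

A descent from the bidual also appears in the work of Effros, Junge and Ruan [EJR, §2]. They regarded a complete contraction $A^*\to B^{**}$ as an element of a von Neumann algebra tensor product, and used the Kaplansky density theorem to replace it by tensors with coefficients in $B$. This gave finite rank approximations for all completely bounded mappings $A^*\to B$, and led to the local reflexivity of noncommutative $L^1$-spaces. In Section 2 we construct a mapping $M_d\to B^{**}$ by a Radon–Nikodym theorem, and use the same density theorem to extend an inequality from $M_d(B)$ to the corresponding tensor. We use the result to obstruct finite rank approximation when the domain is a $C^*$-algebra.

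In Section 3 we show that certain compressions of a bounded mapping have bounded matrix norms up to a prescribed level. These two tools are combined in Section 4, where one averaged trace is replaced by another at a small cost. Iteration gives the required tensor in Section 5. Section 6 contains applications to subquotients and to other group algebras.

Several ideas are borrowed. The telescoping of averaged traces goes back to [En] and [Sz], and appears also in [LS]. Spectral gaps were used to study exactness in [JP] and [Pi1], and quantum expanders were used to test for a maximally entangled state in [AH]. The mapping constructed in Section 2 is a symmetrized form of the adjoint of Accardi and Cecchini [AC]. The recursion was suggested by the compression of nonlocal games in [JN], although no result of that paper is needed.

We use the following notation. Our $C^*$-algebras need not be unital, and inner products are linear in the first variable. The matrix units of $M_d$ are $E_{ij}$, and $\bar g$ is the entrywise conjugate of $g\in M_d$. For a linear mapping $\Phi$ we put $\|\Phi\|_n=\|\mathrm{id}_{M_n}\otimes\Phi\|$, so that $\|\Phi\|_n\le n^2\|\Phi\|$. We call $\Phi$ *approximable* if it is a limit of bounded finite rank mappings, uniformly on compact sets.

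For a $d\times d$ matrix $Z$, whose entries may be rectangular matrices over a $C^*$-algebra, we write
$$R(Z)=\sum_{i,j}Z_{ij}Z_{ij}^*,\qquad C(Z)=\sum_{i,j}Z_{ij}^*Z_{ij}.$$
These are the partial traces of $ZZ^*$ and $Z^*Z$. The element
$$\Omega=\frac1d\sum_{i,j}E_{ij}\otimes E_{ij}$$
is a rank one projection. Compressing to its range shows that, for a $C^*$-algebra $\mathcal N$ and $x_{ij}\in M_d(\mathcal N)$,
$$\Big\|\frac1d\sum_{i,j}(x_{ij})_{ij}\Big\|\le\big\|[x_{ij}]\big\|. \tag{1.1}$$
Given $\Phi:B\to M_d(\mathcal N)$, we define
$$\Phi^\flat:M_d(B)\to\mathcal N,\qquad \Phi^\flat(Z)=\frac1d\sum_{i,j}\Phi(Z_{ij})_{ij}.$$
By (1.1), $\|\Phi^\flat\|\le\|\Phi\|_d$.

## 2. Quantum expanders and the Kaplansky density theorem

We say that unitaries $G_1,\dots,G_\kappa\in M_d$ form an *$\eta$-expander* if
$$\Big\|\frac1\kappa\sum_j\bar G_j\otimes G_j-\Omega\Big\|\le\eta .$$
The following elementary construction (see [AS]) is enough for our purposes.

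**Lemma 2.1.** *If $\eta>0$ and $4d^2\exp(-\kappa\eta^2/4)<1$, then $M_d$ contains an $\eta$-expander with $\kappa$ elements.*

*Proof.* Let $V_z$, $z\in\mathbb Z_d^2$, be the Weyl unitaries. They form an orthogonal basis of $M_d$, and $V_zV_wV_z^*=\chi_w(z)V_w$, where the character $\chi_w$ is nontrivial for $w\ne0$. Identify $\mathbb C^d\otimes\mathbb C^d$ with the Hilbert–Schmidt matrices so that $\bar V\otimes V$ acts by $x\mapsto VxV^*$. Then $\Omega$ is the projection onto the scalars. For $G_j=V_{z_j}$, the norm in question is therefore
$$\max_{w\ne0}\Big|\frac1\kappa\sum_j\chi_w(z_j)\Big|.$$
Choose the $z_j$ independently and uniformly. By Hoeffding's inequality for the real and imaginary parts, each of these averages exceeds $\eta$ in modulus with probability at most $4\exp(-\kappa\eta^2/4)$. ∎

We recall Sakai's linear Radon–Nikodym theorem [Sa, Prop. 1.24.4]. If $0\le\omega\le\rho$ are normal functionals on a von Neumann algebra, then there is an element $0\le h\le1$ such that $\omega(y)=\frac12\rho(hy+yh)$ for all $y$.

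**Lemma 2.2.** *Let $\rho$ be a faithful normal positive functional on a von Neumann algebra $\mathcal N$, which acts normally on a Hilbert space. Suppose that the vectors $\xi,\zeta$ satisfy $\langle y\xi,\xi\rangle+\langle y\zeta,\zeta\rangle\le\rho(y)$ for $y\ge0$. Then there is a unique $T\in\mathcal N$ such that*
$$\langle y\xi,\zeta\rangle=\rho(T^*y+yT^*)\qquad(y\in\mathcal N),$$
*and it satisfies $\|T\|\le1$.*

*Proof.* If the right side vanishes identically, then taking $y=T$ gives $T=0$. This proves uniqueness. For $m=0,\dots,3$, the vector functional of $\xi+i^m\zeta$ is at most $2\rho$. It thus has the form $y\mapsto\rho(h_my+yh_m)$ with $0\le h_m\le1$. By polarization we may take $T^*=\frac14\sum_mi^mh_m$. ∎

If $y_j=G_j$, the tensor $\frac1\kappa\sum\bar G_j\otimes y_j$ is close to $\Omega$, and $R(\Omega)=C(\Omega)=1/d$. Our next result says that a similar approximation exists for arbitrary contractions $y_j$. It is essential that the bound on the partial traces does not deteriorate as $\eta\to0$.

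**Theorem 2.3.** *Let $G_1,\dots,G_\kappa\in M_d$ be an $\eta$-expander, with $\eta>0$. Let $y_1,\dots,y_\kappa$ be contractions in a $C^*$-algebra $B$, and put*
$$Y=\frac1\kappa\sum_j\bar G_j\otimes y_j .$$
*Then there is a $Y'\in M_d(B)$ such that*
$$\|Y-Y'\|\le3\sqrt\eta,\qquad \|R(Y')\|\le\frac9d,\qquad\|C(Y')\|\le\frac9d .$$
*The same holds with $B$ replaced by a space of rectangular matrices over $B$.*

*Proof.* The rectangular case follows from the square one, by working in a matrix algebra over $B$ and compressing the entries of $Y'$.

For $Z\in M_d(B^{**})$ put $S(Z)=d\,(R(Z)+C(Z))$. Then $|\!|\!|Z|\!|\!|=\|S(Z)\|^{1/2}$ is an equivalent norm on $M_d(B)$. Fix $F\in M_d(B)^*$ with $\|F\|=1$, and let $\sigma>0$ be its norm with respect to $|\!|\!|\cdot|\!|\!|$. We shall prove that
$$|F(Y)|\le\sqrt6\,(\sigma+\sqrt\eta). \tag{2.1}$$
By the Hahn–Banach theorem, $Y$ then lies in the closure of
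$$\{Z+Z':\ |\!|\!|Z|\!|\!|\le\sqrt6,\ \|Z'\|\le\sqrt{6\eta}\},$$
and the theorem follows because $\sqrt6<3$.

Let $\varphi$ range over the weak$^*$ compact convex set of positive functionals on $B$ of norm at most one. The function $2\operatorname{Re}F(Z)-\sigma\varphi(S(Z))$ is concave in $Z\in M_d(B)$, and it is affine and continuous in $\varphi$. For each $Z$, its minimum over $\varphi$ is at most $2\sigma|\!|\!|Z|\!|\!|-\sigma|\!|\!|Z|\!|\!|^2\le\sigma$. The minimax theorem [Fa] provides a single $\varphi$ such that
$$2\operatorname{Re}F(Z)\le\sigma+\sigma\varphi(S(Z)) \tag{2.2}$$
for all $Z\in M_d(B)$.

By the Kaplansky density theorem, every element of $M_d(B^{**})$ is the strong$^*$ limit of a bounded net in $M_d(B)$. The normal extensions of both sides of (2.2) are continuous along such nets. Hence (2.2) holds for all $Z\in M_d(B^{**})$.

We next construct an element of $M_d(B^{**})$ to which this can be applied. Write $F(Z)=\langle(\mathrm{id}\otimes\pi)(Z)\xi,\zeta\rangle$, where $\pi$ is a normal representation of $B^{**}$ on $H$, and $\xi,\zeta$ are unit vectors in $K=\mathbb C^d\otimes H$. We let $B^{**}$ and $M_d$ act on their respective factors of $K$, and we put
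$$\rho(y)=\varphi(y)+\langle y\xi,\xi\rangle+\langle y\zeta,\zeta\rangle .$$
Then $\rho(1)\le3$. Let $p$ be the support of $\rho$, and let $\mathcal N=pB^{**}p$. We have $p\xi=\xi$ and $p\zeta=\zeta$.

A contraction $\bar g\in M_d$ commutes with $\mathcal N$, so Lemma 2.2 applies to the vectors $\bar g\xi$ and $\zeta$. By uniqueness, we obtain a linear mapping $\Theta:M_d\to\mathcal N$ with
$$F(\bar g\otimes y)=\rho\big(\Theta(g)^*y+y\,\Theta(g)^*\big). \tag{2.3}$$
This holds for all $y\in B^{**}$, since neither side changes when $y$ is replaced by $pyp$.

We claim that $\|\Theta\|_d\le1$. Let $\Delta=[\Delta_{uv}]\in M_d(M_d)$ be a contraction, and put $T=[\Theta(\Delta_{uv})]$. On $\mathbb C^d\otimes\mathbb C^d\otimes K$, let $Z\in M_d(\mathcal N)$ act as $\sum E_{uv}\otimes1\otimes Z_{uv}$. This action commutes with the contraction $D=\sum1\otimes E_{uv}\otimes\bar\Delta_{uv}$. With $(\varepsilon_u)$ the standard basis of $\mathbb C^d$, put
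$$\tilde\xi=\sum_u\varepsilon_u\otimes\varepsilon_u\otimes\xi,\qquad \tilde\zeta=\sum_u\varepsilon_u\otimes\varepsilon_u\otimes\zeta .$$
By (2.3),
$$(\operatorname{Tr}\otimes\rho)(T^*Z+ZT^*)=\sum_{u,v}\langle Z_{uv}\bar\Delta_{uv}\xi,\zeta\rangle=\langle ZD\tilde\xi,\tilde\zeta\rangle .$$
For $Z\ge0$ we also have
$$\langle ZD\tilde\xi,D\tilde\xi\rangle+\langle Z\tilde\zeta,\tilde\zeta\rangle\le\langle Z\tilde\xi,\tilde\xi\rangle+\langle Z\tilde\zeta,\tilde\zeta\rangle\le(\operatorname{Tr}\otimes\rho)(Z).$$
Lemma 2.2 for $M_d(\mathcal N)$ now gives $\|T\|\le1$, which proves the claim.

Put $\|y\|_\rho^2=\rho(y^*y+yy^*)$ and $Z_0=(\mathrm{id}\otimes\Theta)(\Omega)$. By (2.3), $F(\bar g\otimes\Theta(g))=\|\Theta(g)\|_\rho^2$. Consequently
$$Q:=F(Z_0)=\frac1d\sum_{a,b}\|\Theta(E_{ab})\|_\rho^2=\rho(S(Z_0))\ge\varphi(S(Z_0)).$$
Substituting $Z_0/\sigma$ in (2.2) gives $2Q/\sigma\le\sigma+Q/\sigma$, that is, $Q\le\sigma^2$. The expander inequality and the claim give
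$$\frac1\kappa\sum_j\|\Theta(G_j)\|_\rho^2=F\Big((\mathrm{id}\otimes\Theta)\Big(\frac1\kappa\sum_j\bar G_j\otimes G_j\Big)\Big)\le Q+\eta .$$
Finally, $\|y_j\|_\rho^2\le6$. By (2.3) and the Cauchy–Schwarz inequality,
$$|F(Y)|^2\le\Big(\frac1\kappa\sum_j\|y_j\|_\rho^2\Big)\Big(\frac1\kappa\sum_j\|\Theta(G_j)\|_\rho^2\Big)\le6(\sigma^2+\eta).$$
This proves (2.1). ∎

## 3. Compressions of bounded mappings

The norm of $\Phi^\flat$ can be as large as $d\|\Phi\|$, as one sees by taking $\Phi$ to be the transpose. The situation improves if we first cut down the argument by elements with small partial traces.

We need the dual form of the noncommutative Khintchine inequality of Lust-Piquard and Pisier [LP]. We include its short proof by truncation, which is due to Haagerup and Musat [HM].

**Lemma 3.1.** *Let $x_1,\dots,x_N$ be rectangular matrices of one size over a $C^*$-algebra, with $\|\sum x_ix_i^*\|\le1$ and $\|\sum x_i^*x_i\|\le1$. Let $\gamma_1,\dots,\gamma_N$ be independent standard real Gaussian variables. There is a continuous function $X$ of $\gamma$, with values in the same space of matrices, such that $\|X\|\le\sqrt3$ everywhere and $\mathbb E\,\gamma_iX=x_i$.*

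*Proof.* For $X_0=\sum\gamma_ix_i$ we have
$$\mathbb E(X_0^*X_0)^2=\sum_{i,j}\big(x_i^*x_ix_j^*x_j+x_i^*x_jx_j^*x_i+x_i^*x_jx_i^*x_j\big).$$
The first two sums have norm at most one. So does the third, by the Cauchy–Schwarz inequality and the bound for the second. Thus $\|\mathbb E(X_0^*X_0)^2\|\le3$, and likewise $\|\mathbb E(X_0X_0^*)^2\|\le3$.

Put $c=\sqrt3/2$ and $w(s)=\min(1,c/s)$, with $w(0)=1$. Let $X'=X_0w(|X_0|)$ and $X''=X_0-X'$. Then $\|X'\|\le c$. Since $(s-c)_+\le s^2/(4c)$, both $\mathbb EX''^*X''$ and $\mathbb EX''X''^*$ have norm at most $3/(16c^2)=1/4$. By Bessel's inequality, the elements
$$2\,\mathbb E\,\gamma_iX''=2(x_i-\mathbb E\,\gamma_iX')$$
again satisfy the hypothesis. Repeating the construction gives a uniformly convergent series whose sum has the required coefficients and has norm at most $2c$. ∎

For the rest of this section we fix an integer $1\le n\le d$ and contractions $e,f\in M_d(B)$ such that
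$$\|R(e)\|\le\frac1n,\qquad\|C(f)\|\le\frac1n. \tag{3.1}$$
Given a bounded mapping $\Phi:B\to M_d(\mathcal N)$, we define its *compression* by
$$\Phi':M_d(B)\to\mathcal N,\qquad\Phi'(Z)=\Phi^\flat(eZf). \tag{3.2}$$

**Proposition 3.2.** *For every $r\ge1$, we have $\|\Phi'\|_{nr}\le12\,\|\Phi\|_r$.*

*Proof.* On replacing $\Phi,e,f$ by $\mathrm{id}_{M_r}\otimes\Phi$, $1_r\otimes e$ and $1_r\otimes f$, we may assume that $r=1$.

For $1\le i,j\le d$ and $1\le u,v\le n$, let $a^{iu}\in M_{1,nd}(B)$ have the $i$th row of $e$ in its $u$th block and zeros elsewhere. Let $b^{jv}\in M_{nd,1}(B)$ have the $j$th column of $f$ in its $v$th block and zeros elsewhere. Then
$$\sum a^{iu}(a^{iu})^*=nR(e),\qquad\sum(a^{iu})^*a^{iu}=1_n\otimes e^*e,$$
$$\sum(b^{jv})^*b^{jv}=nC(f),\qquad\sum b^{jv}(b^{jv})^*=1_n\otimes ff^*.$$
Let $g$ and $h$ be independent $d\times n$ standard real Gaussian matrices. Lemma 3.1 gives a row $a(g)$ and a column $b(h)$, each of norm at most $\sqrt3$, such that
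$$\mathbb E\,g_{iu}a(g)=a^{iu},\qquad\mathbb E\,h_{jv}b(h)=b^{jv}.$$

If $Z=[Z_{uv}]\in M_n(M_d(B))$, then $a^{iu}Zb^{jv}=(eZ_{uv}f)_{ij}$. By independence,
$$[\Phi'(Z_{uv})]_{u,v}=\frac1d\,\mathbb E\Big[g^{T}\,\Phi\big(a(g)Zb(h)\big)\,h\Big].$$
We have $\mathbb E\|g\|\le\sqrt d+\sqrt n\le2\sqrt d$ by [DS, Th. II.13], and similarly for $h$. The right side therefore has norm at most $12\|\Phi\|\|Z\|$. ∎

Compression has a much stronger effect on finite rank mappings. For such a mapping, let $\nu_0(\Phi)$ be the infimum of $\sum\|\varphi_i\|\|x_i\|$ over all finite representations $\Phi=\sum\varphi_i(\cdot)x_i$.

**Lemma 3.3.** *If $\Phi$ has finite rank, then so does $\Phi'$, and $\nu_0(\Phi')\le\nu_0(\Phi)/n$.*

*Proof.* It suffices to consider $\Phi(b)=\langle\pi(b)\xi,\zeta\rangle x$, where $\pi$ is a representation and $\xi,\zeta,x$ have norm one. Put $\xi_j=(\pi(f_{lj})\xi)_l$ and $\zeta_i=(\pi(e_{il})^*\zeta)_l$. Then
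$$\Phi'(Z)=\frac1d\sum_{i,j}\langle(\mathrm{id}\otimes\pi)(Z)\xi_j,\zeta_i\rangle\,x_{ij}.$$
By (3.1), $\sum\|\xi_j\|^2\le1/n$ and $\sum\|\zeta_i\|^2\le1/n$. Hence
$$\nu_0(\Phi')\le\frac1d\sum_{i,j}\|\xi_j\|\|\zeta_i\|\le\frac1n .$$
∎

## 4. Controlled unitaries and averaged traces

Elements satisfying (3.1) will be obtained by functional calculus.

**Lemma 4.1.** *Given $Z_1,\dots,Z_r\in M_d(B)$ and $\delta>0$, there are positive contractions $e,f\in M_d(B)$ such that, for all $s$,*
$$\|Z_s-eZ_s\|\le\frac\delta2,\qquad\|Z_s-Z_sf\|\le\frac\delta2,$$
*and*
$$R(e)\le\delta^{-2}\sum_sR(Z_s),\qquad C(f)\le\delta^{-2}\sum_sC(Z_s).$$

*Proof.* Put $x=\sum Z_sZ_s^*$ and $e=x(x+\delta^2)^{-1}$. Then
$$\|(1-e)Z_s\|^2\le\|(1-e)x(1-e)\|\le\delta^2/4 .$$
Also $e^2\le\delta^{-2}x$, and we may take partial traces. The construction of $f$ is symmetric. ∎

Let $\mathcal N$ be a von Neumann algebra with a normal tracial state $\tau'$, and let $X'_1,\dots,X'_{k'}$ be unitaries in $\mathcal N$. Suppose that $k'$ divides $d$, and fix a function $\alpha:\{1,\dots,d\}\to\{1,\dots,k'\}$ whose fibres have equal size. We give $\mathcal M=M_d(\mathcal N)$ the tracial state $\tau=\operatorname{tr}\otimes\tau'$, and we regard $M_d$ as a subalgebra of $\mathcal M$.

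Given an $\eta$-expander $G_1,\dots,G_\kappa\in M_d$, we define unitaries in $\mathcal M$ by
$$W=\sum_{a=1}^dE_{aa}\otimes X'_{\alpha(a)},\qquad X_{jl}=G_jWG_l\quad(1\le j,l\le\kappa). \tag{4.1}$$
The number $k'$ may be much larger than $\kappa^2$. Nevertheless, an averaged trace over the $X_{jl}$ can be exchanged for one over the $X'_s$.

**Proposition 4.2.** *In this situation, suppose that $\delta>0$ and that the integer $1\le n\le d$ satisfies*
$$9n\max(\kappa,k')\le\delta^2d. \tag{4.2}$$
*Let $y_{jl}$ be contractions in a $C^*$-algebra $B$. Then there are contractions $y'_1,\dots,y'_{k'},e,f\in M_d(B)$ such that (3.1) holds and, for every bounded mapping $\Phi:B\to\mathcal M$,*
$$\bigg|\frac1{\kappa^2}\sum_{j,l}\tau\big(\Phi(y_{jl})X_{jl}^*\big)-\frac9{k'}\sum_s\tau'\big(\Phi'(y'_s)X_s'^*\big)\bigg|\le(12\sqrt\eta+2\delta)\,\|\Phi\|_{d^3}.$$
*Here $\Phi'$ is the compression (3.2).*

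*Proof.* Denote the first average by $I$. We apply Theorem 2.3 once for each of the two expanders in (4.1). None of the elements that we choose will depend on $\Phi$.

*The left expander.* For each $l$, define a functional on $M_d(B)$ by
$$L_l(Z)=\sum_{i,a}\tau\big(\Phi(Z_{ia})(E_{ia}WG_l)^*\big)=\frac1d\sum_{i,a}\tau'\Big(\big(\Phi(Z_{ia})G_l^*W^*\big)_{ia}\Big).$$
By (1.1), $\|L_l\|\le\|\Phi\|_d$. We have $L_l(\bar G_j\otimes y)=\tau(\Phi(y)X_{jl}^*)$, and thus
$$I=\frac1\kappa\sum_lL_l(Y_l),\qquad Y_l=\frac1\kappa\sum_j\bar G_j\otimes y_{jl}.$$
Choose $Y_l'$ by Theorem 2.3, and then choose $e$ by Lemma 4.1 for the family $(Y'_l)$. By (4.2),
$$\|R(e)\|\le\frac{9\kappa}{\delta^2d}\le\frac1n.$$
Moreover,
$$\Big|I-\frac1\kappa\sum_lL_l(eY'_l)\Big|\le\Big(3\sqrt\eta+\frac\delta2\Big)\|\Phi\|_d. \tag{4.3}$$

*The right expander.* We write the entries of a column $c\in M_{d^2,1}(B)$ as $c^{ia}$, where $1\le i,a\le d$. Let $\tilde e=e\otimes1_d$, so that $(\tilde ec)^{ia}=\sum_pe_{ip}c^{pa}$. Define columns $c_l$ by
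$$c_l^{ia}=\frac{\sqrt d}3\,(Y'_l)_{ia}.$$
They are contractions, since $c_l^*c_l=\frac d9C(Y_l')$.

For a $d\times d$ matrix $z=[z_{bj}]$ of such columns, put
$$K(z)=\frac1{\sqrt d}\sum_{i,a,b,j}\tau\Big(\Phi\big((\tilde ez_{bj})^{ia}\big)\,(E_{ia}WE_{bj})^*\Big).$$
Then $3K(\bar G_l\otimes c_l)=L_l(eY_l')$.

To estimate $K$, let $V\in M_{d^2,1}(\mathcal M)$ be the column with entries $d^{-1/2}E_{ia}W$. It satisfies $V^*V=1$. Put $x_{bj}=V^*\Phi(\tilde ez_{bj})\in\mathcal M$, where $\Phi$ is applied entrywise. Then $\|[x_{bj}]\|\le\|\Phi\|_{d^3}\|z\|$. Since $\tau$ is a trace,
$$K(z)=\sum_{b,j}\tau(x_{bj}E_{jb})=\frac1d\sum_{b,j}\tau'\big((x_{bj})_{bj}\big).$$
It follows from (1.1) that $\|K\|\le\|\Phi\|_{d^3}$.

The rectangular case of Theorem 2.3 gives a matrix $z$ within $3\sqrt\eta$ of $\frac1\kappa\sum_l\bar G_l\otimes c_l$, such that $\|R(z)\|\le9/d$ and $\|C(z)\|\le9/d$. For this $z$,
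$$\Big|\frac1\kappa\sum_lL_l(eY'_l)-3K(z)\Big|\le9\sqrt\eta\,\|\Phi\|_{d^3}. \tag{4.4}$$

*The controlled unitary.* Define $Z_a\in M_d(B)$ by $(Z_a)_{ij}=\sqrt d\,z_{aj}^{ia}$. We have
$$E_{ia}WE_{bj}=\begin{cases}E_{ij}\otimes X'_{\alpha(a)}&\text{if }a=b,\\0&\text{otherwise.}\end{cases}$$
Therefore
$$K(z)=\frac1d\sum_a\tau'\big(\Phi^\flat(eZ_a)X_{\alpha(a)}'^*\big). \tag{4.5}$$

Let $\hat z\in M_{d^2}(B)$ be the matrix whose columns are the $z_{bj}$. Then $\hat z\hat z^*=R(z)$, and $Z_a$ is a submatrix of $\sqrt d\,\hat z$. Hence $\|Z_a\|\le3$. Furthermore,
$$\sum_aC(Z_a)\le d\,C(z)\le9.$$
Let $Z'_s$ be the average of the $Z_a$ over the fibre $\alpha^{-1}(s)$. Then $\|Z'_s\|\le3$, and the operator convexity of $Z\mapsto Z^*Z$ gives $\sum_sC(Z'_s)\le9k'/d$.

Choose $f$ by Lemma 4.1 for the family $(Z'_s)$. By (4.2), $\|C(f)\|\le1/n$. Put $y'_s=Z'_s/3$. It follows from (4.5) and $\|\Phi^\flat\|\le\|\Phi\|_d$ that
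$$\Big|3K(z)-\frac9{k'}\sum_s\tau'\big(\Phi^\flat(ey'_sf)X_s'^*\big)\Big|\le\frac{3\delta}2\|\Phi\|_d. \tag{4.6}$$
Adding (4.3), (4.4) and (4.6) completes the proof. ∎

## 5. The failure of the approximation property for $C^*(\mathbb F_2)$

Each use of Propositions 3.2 and 4.2 costs only a constant factor. We can therefore iterate them with parameters that grow geometrically. We make no attempt to optimize the constants.

Fix a power of two $t\ge2^{400}$. Put $n=2^{312}$ and, for $m\ge0$,
$$t_m=2^{8m}t,\quad d_m=t_m^{13},\quad\kappa_m=t_m^5,\quad k_m=\kappa_m^2,\quad\eta_m=t_m^{-2},\quad\delta_m=t_m^{-1}.$$
Then $k_{m+1}=2^{80}t_m^{10}$ divides $d_m$, and $n\le d_m$. We also have
$$9nk_{m+1}\le t_m^{11}=\delta_m^2d_m,\qquad d_{m+1}^3=n\,d_m^3. \tag{5.1}$$
Since $4t_m^{26}e^{-t_m/4}<1$, Lemma 2.1 provides an $\eta_m$-expander with $\kappa_m$ elements in $M_{d_m}$. We fix one for each $m$, together with a function $\alpha$ as in Section 4.

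For $0\le m\le L$ we define a matrix algebra $\mathcal N_{m,L}$, with $k_m$ distinguished unitaries, by downward induction on $m$. We start with $\mathcal N_{L,L}=\mathbb C$, where all the unitaries equal $1$. We then let $\mathcal N_{m,L}=M_{d_m}(\mathcal N_{m+1,L})$, with the unitaries given by (4.1).

Fix a free ultrafilter on $\mathbb N$, and let $(\mathcal M_m,\tau_m)$ be the tracial ultraproduct of the $\mathcal N_{m,L}$ with respect to $L$. Then
$$\mathcal M_m=M_{d_m}(\mathcal M_{m+1}).$$
The distinguished unitaries define unitaries $X^{(m)}_1,\dots,X^{(m)}_{k_m}\in\mathcal M_m$, and consecutive families are related by (4.1). At level zero we write $\mathcal M$, $\tau$ and $X_1,\dots,X_k$, where $k=t^{10}$.

We recall that the dual of $A\otimes_\pi\mathcal M_*$ is the space of bounded mappings $\Phi:A\to\mathcal M$. We write $\beta(\Phi)$ for the pairing.

**Theorem 5.1.** *Let $y_1,\dots,y_k$ be contractions in a $C^*$-algebra $A$. There is a tensor $\beta\in A\otimes_\pi\mathcal M_*$ with the following properties:*

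(a) *$\beta(\Phi)=0$ for every bounded finite rank mapping $\Phi:A\to\mathcal M$;*

(b) *for every completely bounded mapping $\Phi:A\to\mathcal M$,*
$$\Big|\beta(\Phi)-\frac1k\sum_j\tau\big(\Phi(y_j)X_j^*\big)\Big|\le\frac{25}t\,\|\Phi\|_{cb}.$$

*Proof.* Put $B_0=A$, $B_{m+1}=M_{d_m}(B_m)$ and $y_j^{(0)}=y_j$. By (5.1) we may apply Proposition 4.2 repeatedly. We obtain contractions $y^{(m)}_j\in B_m$, for $j\le k_m$, and elements $e_m,f_m\in B_{m+1}$ satisfying (3.1).

Given a bounded mapping $\Phi:A\to\mathcal M$, let $\Phi^{(0)}=\Phi$. Let $\Phi^{(m+1)}:B_{m+1}\to\mathcal M_{m+1}$ be the compression of $\Phi^{(m)}$ by $e_m$ and $f_m$. Define
$$\beta_m(\Phi)=\frac{9^m}{k_m}\sum_j\tau_m\Big(\Phi^{(m)}\big(y_j^{(m)}\big)\big(X_j^{(m)}\big)^*\Big).$$
On expanding the compressions, we see that this is a finite sum of terms $\omega(\Phi(b))$, where $b\in A$ and $\omega\in\mathcal M_*$ do not depend on $\Phi$. Thus $\beta_m$ belongs to the algebraic tensor product $A\otimes\mathcal M_*$.

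By Proposition 3.2 and (5.1),
$$\|\Phi^{(m)}\|_{d_m^3}\le12^m\|\Phi\|_{d_0^3}.$$
Proposition 4.2 then gives
$$|\beta_m(\Phi)-\beta_{m+1}(\Phi)|\le9^m\cdot\frac{14}{t_m}\cdot12^m\|\Phi\|_{d_0^3}=\frac{14}t\Big(\frac{108}{256}\Big)^m\|\Phi\|_{d_0^3}. \tag{5.2}$$
Since $\|\Phi\|_{d_0^3}\le d_0^6\|\Phi\|$, the sequence $(\beta_m)$ is Cauchy in the projective norm. Let $\beta$ be its limit. Summing (5.2) over $m$ proves (b), because $14\cdot256/148<25$.

If $\Phi$ has finite rank, Lemma 3.3 gives
$$|\beta_m(\Phi)|\le9^m\|\Phi^{(m)}\|\le(9/n)^m\,\nu_0(\Phi).$$
The right side tends to zero, which proves (a). ∎

**Corollary 5.2.** *Suppose that $\Phi:A\to\mathcal M$ is completely bounded, and that there are contractions $y_1,\dots,y_k\in A$ with*
$$\Big|\frac1k\sum_j\tau\big(\Phi(y_j)X_j^*\big)\Big|>\frac{25}t\,\|\Phi\|_{cb}.$$
*Then $\Phi$ is not approximable, and $A$ does not have the AP.*

*Proof.* Let $\beta$ be as in Theorem 5.1. By (b), $\beta(\Phi)\ne0$. Like every element of the projective tensor product, $\beta$ can be written as $\sum b_i\otimes\omega_i$ with $\|b_i\|\to0$ and $\sum\|\omega_i\|<\infty$. It is therefore continuous for uniform convergence on the compact set $\{b_i\}\cup\{0\}$. By (a), it vanishes on all approximable mappings, and so $\Phi$ is not approximable. If $A$ had the AP, every bounded mapping defined on $A$ would be approximable. ∎

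If $\Lambda$ is a subgroup of a discrete group $\Gamma$, then $C^*(\Lambda)$ is a subalgebra of $C^*(\Gamma)$ and is the range of a conditional expectation (see [BO, §2.5]). We write $U_1,\dots,U_k$ for the generators of $C^*(\mathbb F_k)$.

**Theorem 5.3.** *The $C^*$-algebra $C^*(\mathbb F_2)$ does not have the approximation property. The same is true of $C^*(\Gamma)$ for every discrete group $\Gamma$ which contains $\mathbb F_2$.*

*Proof.* Such a group contains $\mathbb F_k$. Compose the conditional expectation onto $C^*(\mathbb F_k)$ with the $*$-homomorphism determined by $U_j\mapsto X_j$. We obtain a complete contraction $\Phi:C^*(\Gamma)\to\mathcal M$ with
$$\frac1k\sum_j\tau\big(\Phi(U_j)X_j^*\big)=1>\frac{25}t.$$
Corollary 5.2 applies. ∎

## 6. Subquotients and group C\*-algebras

The span of $U_1,\dots,U_k$ is the space $\ell^1_k$ with its maximal operator space structure. A $C^*$-algebra with the AP has to stay at a polynomial distance from this space.

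**Theorem 6.1.** *Let $k=t^{10}$, where $t\ge2^{400}$ is a power of two. Suppose that $A$ is a $C^*$-algebra with the AP, and that $y_1,\dots,y_k\in A$ are linearly independent contractions. Then the mapping $T:y_j\mapsto U_j$, defined on their span, satisfies*
$$\|T\|_{cb}\ge\frac{k^{1/10}}{25}.$$

*Proof.* The $X_j$ are the images of unitaries $\tilde X_j$ in the injective algebra $\prod_L\mathcal N_{0,L}$. Compose $T$ with the $*$-homomorphism $U_j\mapsto\tilde X_j$. By the Arveson–Wittstock theorem, the composition extends to $A$ with no increase in its completely bounded norm. Passing to the quotient $\mathcal M$, we obtain a mapping $\Phi:A\to\mathcal M$ with $\Phi(y_j)=X_j$ and $\|\Phi\|_{cb}\le\|T\|_{cb}$. By Corollary 5.2, $1\le25\|T\|_{cb}/t$. ∎

**Corollary 6.2.** *If a $C^*$-subalgebra of $A$ has $C^*(\mathbb F_2)$ as a quotient, then $A$ does not have the AP. In particular, $C^*(\mathbb F_2)$ does not embed in any $C^*$-algebra with the AP.*

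*Proof.* Lift the unitaries $U_j\in C^*(\mathbb F_k)\subseteq C^*(\mathbb F_2)$ to contractions $y_j$ in the subalgebra. They are linearly independent, and $y_j\mapsto U_j$ is completely contractive. This is incompatible with the inequality in Theorem 6.1. ∎

Taking $A=B(\ell^2)$, we recover Szankowski's theorem. Theorem 6.1 also applies to Pisier's $C^*$-algebra with the weak expectation property and the local lifting property [Pi2]. That algebra contains every finite-dimensional subspace of $C^*(\mathbb F_2)$ almost completely isometrically, and so it fails the AP.

**Corollary 6.3.** *If $\Gamma$ is a finitely generated linear group, then $C^*(\Gamma)$ has the AP if and only if $\Gamma$ is amenable.*

*Proof.* If $\Gamma$ is amenable, then $C^*(\Gamma)$ is nuclear. Otherwise $\Gamma$ contains $\mathbb F_2$ by the Tits alternative [Ti], and Theorem 5.3 applies. ∎

We end with the intermediate completions of Brown and Guentner [BG]. The algebra $C^*_{\ell^p}(\Gamma)$ is the completion of $\mathbb C[\Gamma]$ with respect to the unitary representations that have a dense subspace of vectors with matrix coefficients in $\ell^p(\Gamma)$. For $p=2$ it is the reduced algebra.

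**Corollary 6.4.** *If $\Gamma$ contains $\mathbb F_2$ and $10<p<\infty$, then $C^*_{\ell^p}(\Gamma)$ does not have the AP.*

*Proof.* Choose $t$ so large that $r=(2k)^{-1/p}$ exceeds $25k^{-1/10}=25/t$. Fix a copy of $\mathbb F_k$ in $\Gamma$, with generators $g_j$ and word length $|\cdot|$. Let $\pi$ be its representation with $\pi(g_j)=X_j$.

The function $r^{|g|}$ is positive definite on $\mathbb F_k$ by [Ha]. Hence the $\mathcal M$-valued function $\psi(g)=r^{|g|}\pi(g)$, extended by zero to $\Gamma$, is completely positive definite. Since $(2k-1)r^p<1$, we have $\sum_g\|\psi(g)\|^p<\infty$.

The minimal dilation of $\psi$ has a dense subspace of vectors whose coefficients are finite sums of two-sided translates of coefficients of $\psi$. These coefficients lie in $\ell^p(\Gamma)$. Thus $\psi$ extends to a unital completely positive mapping $\Phi:C^*_{\ell^p}(\Gamma)\to\mathcal M$, with $\Phi(g_j)=rX_j$. Corollary 5.2 completes the proof. ∎

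By Haagerup's theorem, the conclusion is false for $\Gamma=\mathbb F_2$ and $p=2$. Our estimates do not decide the range $2<p\le10$.
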